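\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\avint}{\mathop{\rlap{$\mskip3mu-$}\int}\nolimits}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}

\title{Angular Energy Quantization for Maps with Integrable Laplacian and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Laurain and Rivi\`ere proved that the angular part of the energy is quantized along sequences of solutions to planar elliptic systems with antisymmetric $L^2$ potentials. We show that no equation is needed: angular quantization holds for every sequence bounded in $W^{1,2}$ whose Laplacians are bounded as measures. It holds in the Lorentz space $L^{2,q}$ for every $q>1$, and it fails for $q=1$ even for antisymmetric potentials. In particular the area is always quantized. Under the same hypothesis we prove that neck regions carry no angular energy in any dimension. This follows from a local form of the inequality
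$\int\dist(\nabla u,\{\mathrm{rank}\le1\})^2\le C\|u\|_{BMO}\|\Delta u\|_{L^1}$.
\end{abstract}

\medskip

{\bf A.M.S. Classification:} 35J47, 35B44, 35A23, 46E30, 58E20

\tableofcontents

\section*{Introduction}

The Dirichlet energy of a map from a surface is unchanged by dilations, so a sequence of bounded energy can lose compactness at points. Rescaling recovers part of the lost energy in the form of maps defined on the whole plane, the {\it bubbles}. The rest lies in the {\it necks}, the long annuli which separate the scales. Proofs that necks carry no energy usually have two parts. One shows first that the angular derivative is small, and then compares the radial derivative with it by a Pohozaev identity.

Laurain and Rivi\`ere \cite{LR} found that the first part does not depend on the variational origin of the problem. They consider, on the unit disc $B_1$, the systems
\begin{equation}\label{sys}
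-\Delta u_k=\Omega_k\cdot\nabla u_k,\qquad \int_{B_1}\big(|\nabla u_k|^2+|\Omega_k|^2\big)\le M,
\end{equation}
where $\Omega_k$ takes values in $so(n)\otimes\R^2$. By \cite{Ri}, this class contains the Euler--Lagrange equations of the conformally invariant Lagrangians with quadratic growth. Their main theorem says that, once the weak limit and finitely many bubbles are subtracted from $u_k$, the derivative of the remainder along
\begin{equation}\label{LRfield}
X_k=\nabla^\perp d_k,\qquad d_k(x)=\min_i\big(\lambda_k^i+|x-a_k^i|\big),
\end{equation}
tends to zero in $L^2_{loc}$. Here $a^i_k$ and $\lambda_k^i$ are the centres and the scales of the bubbles, some of which may be constant.

Their proof uses antisymmetry twice. It gives the $\eps$-regularity which locates the necks, and the conservation law to which Wente's inequality is applied. For a general potential both are lost, and solutions need not even be bounded \cite{Fr}. What remains of (\ref{sys}) is an $L^1$ bound on $\Delta u_k$. The purpose of this paper is to show that this bound is enough.

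In this generality the number of necks is unbounded, and the angular direction has to be defined accordingly.

\begin{defi}
A {\bf system of centres} is an at most countable family $(b_j,t_j)\in\R^2\times(0,\infty)$ such that, for almost every $x$, the infimum
$$d(x)=\inf_j\ t_j|x-b_j|$$
is attained at exactly one index. The {\bf cell} $V_j$ is the set where this index is $j$. The {\bf angular field} is $X=(x-b_j)^\perp/|x-b_j|$ on $V_j$.
\end{defi}

We write $\|\mu\|$ for the total variation of a measure $\mu$. Our main result is the following.

\begin{thm}\label{main}
Let $u_k\in W^{1,2}(B_1,\R^n)$ be any sequence such that $\Delta u_k$ is a measure and
\begin{equation}\label{hyp}
\int_{B_1}|\nabla u_k|^2+\|\Delta u_k\|\le M .
\end{equation}
Along a subsequence, $\nabla u_k\rightharpoonup\nabla u_\infty$ in $L^2$, and there exist $L\in\{0,1,\dots,\infty\}$ and
\begin{enumerate}
\item $L$ non-constant maps $\omega^i:\R^2\to\R^n$ with $\sum_i\big(\int|\nabla\omega^i|^2+\|\Delta\omega^i\|\big)\le M$,
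\item points $a^i_k\to a^i\in B_1$ and scales $\lambda_k^i\to0$ with $\nabla\big(u_k(a_k^i+\lambda_k^i\,\cdot)\big)\rightharpoonup\nabla\omega^i$ in $L^2_{loc}$,
\item integers $l_k\le L$ tending to $L$, and systems of centres with angular fields $X_k$,
\end{enumerate}
such that the remainder
$$w_k=u_k-u_\infty-\sum_{i=1}^{l_k}\omega_k^i,\qquad \omega_k^i(x)=\omega^i\Big(\frac{x-a_k^i}{\lambda_k^i}\Big),$$
satisfies $\nabla w_k\to0$ in $L^{2,\infty}_{loc}(B_1)$ and
\begin{equation}\label{concl}
\p_{X_k}w_k\to0\quad\hbox{in }L^{2,q}_{loc}(B_1)\quad\hbox{for every }q>1 .
\end{equation}
More precisely, $\nabla w_k-Y_k\to0$ in these spaces, where on each cell $Y_k$ is the gradient of a map which is radial about the centre of the cell.

If moreover $u_k$ solves (\ref{sys}) with $\Omega_k$ antisymmetric, then $L$ is finite, and $u_\infty$ and the $\omega^i$ solve systems of the same type. In that case (\ref{concl}) also holds with the field (\ref{LRfield}), after finitely many constant bubbles are added to the list.
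\end{thm}

The last assertion, with $q=2$, is the quantization theorem of \cite{LR}. The statement is optimal in three respects, as we show in the appendix.
\begin{itemize}
\item The convergence (\ref{concl}) fails for $q=1$, for every choice of unit fields $X_k$, even when the potentials are antisymmetric.
\item Without antisymmetry the number of centres cannot be bounded, even when $\Omega_k\to0$ in $L^2$.
\item The norms $\|\Delta u_k\|$ cannot be allowed to diverge, however slowly.
\end{itemize}

If $\Delta v$ is a finite measure in the plane, then in general $\nabla v$ is only in $L^{2,\infty}$. Theorem \ref{main} rests on the fact that the loss is confined to one radial direction at each point. Let $\bar v^z(x)$ be the mean of $v$ over the circle of centre $z$ through $x$.

\begin{thm}\label{CZ}
Let $v\in W^{1,1}(\R^2,\R^n)$ have compact support, and let $\Delta v$ be a finite measure. There is a system of centres such that, for every $q>1$,
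$$\|\p_Xv\|_{2,q}\le\Big\|\nabla v-\sum_j{\bf 1}_{V_j}\nabla\bar v^{b_j}\Big\|_{2,q}\le C_q\,\|\Delta v\| ,$$
where $C_q$ depends only on $q$. No such inequality holds for $q=1$.
\end{thm}

Theorem \ref{main} has the following consequence, in which the centres do not appear. We write $H(u)=|\p_1u|^2-|\p_2u|^2-2i\,\p_1u\cdot\p_2u$ for the Hopf differential.

\begin{thm}\label{area}
The decomposition of theorem \ref{main} can be chosen with the following properties. For every locally Lipschitz, positively $2$-homogeneous function $\Phi$ which vanishes on the matrices of rank one,
$$\Phi(\nabla u_k)\,dx\ \rightharpoonup\ \Phi(\nabla u_\infty)\,dx+\sum_i\Big(\int_{\R^2}\Phi(\nabla\omega^i)\Big)\delta_{a^i}$$
as measures on $B_1$. In particular this holds for the area element $|\p_1u\wedge\p_2u|$. If in addition $H(u_k)$ is locally equi-integrable, then the bubbles are weakly conformal and $\nabla w_k\to0$ in $L^2_{loc}(B_1)$.
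\end{thm}

For instance, the area identity holds for maps of bounded energy into a closed manifold whose tension fields are bounded in $L^1$, although the energy identity fails for them \cite{Pa}. Critical points of conformally invariant Lagrangians have holomorphic Hopf differentials, so the last sentence of the theorem contains the energy identity of \cite{LR}.

\medskip

The angular energy also makes sense in dimension $m\ge2$. Let $\sigma(A)$ be the Euclidean distance from an $n\times m$ matrix $A$ to the matrices of rank at most one. Thus $\sigma(\nabla u(x))^2$ is the energy density of $u$ in the $m-1$ directions orthogonal to the best ``radial'' direction at $x$. For $m=2$ we have $\sigma(A)=\min_{|X|=1}|AX|$. Given a map $u$ on an open set $U\subset\R^m$ and $\eps>0$, we define the {\it concentration radius} and the {\it neck region} by
$$\rho_\eps(x)=\sup\Big\{\rho\le\dist(x,\p U)\ :\ \avint_{B_s(x)}|u-u_{B_s(x)}|\le\eps\ \hbox{ for all }s<\rho\Big\},$$
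$$N_\eps(u)=\{x\in U\ :\ |\nabla u(x)|\ge1/\rho_\eps(x)\}.$$
So $x$ is a neck point when the blow-ups of $u$ at $x$, at the scale $1/|\nabla u(x)|$ and at all smaller scales, are $\eps$-close to constants.

\begin{thm}\label{high}
Let $U\subset\R^m$ be open, $m\ge2$, and let $u\in W^{1,1}_{loc}(U,\R^n)$ be such that $\Delta u$ is a finite measure. There is $C$, depending only on $m$, such that for every $\eps>0$
\begin{equation}\label{highloc}
\int_U\Big(\sigma(\nabla u)-\frac{C\eps}{\rho_\eps}\Big)_+^2\le C\,\eps\,\|\Delta u\| .
\end{equation}
In particular, if $U=\R^m$ and $u\in BMO$, then
\begin{equation}\label{highglob}
\int_{\R^m}\sigma(\nabla u)^2\le C\,\|u\|_{BMO}\,\|\Delta u\| .
\end{equation}
Moreover, every sequence which satisfies (\ref{hyp}) on $U$ satisfies, for $0<\eps\le1$,
\begin{equation}\label{highneck}
\sup_k\int_{N_\eps(u_k)}\sigma(\nabla u_k)^2\le C\,M\,\eps .
\end{equation}
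\end{thm}

The points of large gradient outside the neck region belong to bubbles. Indeed, let $x_k\notin N_\eps(u_k)$ be Lebesgue points converging in $U$, with $|\nabla u_k(x_k)|\to\infty$. Their concentration radii $\rho_k$ tend to zero, and $u_k(x_k+\rho_k\,\cdot)$ has mean oscillation exactly $\eps$ on the unit ball. These maps subconverge, modulo constants, to a non-constant limit as soon as $\rho^{2-m}\int_{B_\rho(x)}|\nabla u_k|^2$ is locally uniformly bounded. For $m\ge3$ we claim only the absence of angular energy in the necks. We give no decomposition into a sum of bubbles and say nothing about the radial energy.

\medskip

The earlier extensions of \cite{LR} known to us keep some form of $\eps$-regularity. Lamm and Sharp \cite{LS} keep antisymmetry and allow a right-hand side bounded in $L\log L$; under a bound on the Hopf differential they obtain $W^{2,1}$ estimates and energy identities. Wang, Wei and Zhang \cite{WWZ} treat approximate harmonic maps with tension fields bounded in $L^p$, $p>1$. Da Lio, Gianocca and Rivi\`ere \cite{DGR} prove $L^{2,1}$ quantization for conformally invariant Lagrangians. The closest result is that of Li and Qi \cite{LQ}. They prove that the non-radial energy vanishes on a long cylinder without assuming an equation. However, on every piece of fixed length they require a $W^{2,p}$ estimate with $p>1$, and that $\|\Delta u\|_{L^1}$ be small compared with $\|\nabla u\|_{L^2}$.

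In higher dimension, Lin and Rivi\`ere \cite{LiR} derived the energy identity for stationary harmonic maps from an $L^1$ bound on the full Hessian. Naber and Valtorta \cite{NV} proved the identity for all closed targets, and the Hessian bound was obtained very recently in \cite{H1,H2}. These works use the harmonic map equation and the monotonicity formula, whereas theorem \ref{high} uses neither. If $\|\Delta u\|$ is replaced by $\|\nabla^2u\|$, then (\ref{highglob}) holds for the whole gradient, see \cite{Le}. With $\|\Delta u\|$ it does not, as truncated logarithms show.

Under a bound on $\|\Delta u\|$ alone, cancellations are known for signed integrands with mean zero on spheres. They underlie Delort's theorem on vortex sheets \cite{De} and Stolyarov's proof of Maz'ya's $\Phi$-inequalities \cite{St}. Theorems \ref{CZ} and \ref{high} estimate non-negative quantities.

We borrow several tools. The scheme which combines a Lorentz bound with smallness in $L^{2,\infty}$ is that of \cite{LiR,LR}, and the bubbles are extracted as in \cite{So,Ge}. The centres of theorem \ref{CZ} are chosen at random, by the Poisson sampling device of Li and El Gamal \cite{LE}. In theorem \ref{high} we sum the increments of the $L^1$ norms of successive averages of a measure, as is done for martingales in \cite{ASW}.

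\section{Lorentz spaces and a mean value formula}

For $1\le q<\infty$ we use the following quasi-norms, which are equivalent to the usual Lorentz norms:
$$\|f\|_{2,q}^q=\int_0^\infty\big(\tau^2\,|\{|f|>\tau\}|\big)^{q/2}\,\frac{d\tau}\tau,\qquad \|f\|^2_{2,\infty}=\sup_{\tau>0}\ \tau^2\,|\{|f|>\tau\}| .$$
The spaces $L^{2,q}$ increase with $q$, and $L^{2,2}=L^2$. The definition gives
\begin{equation}\label{interp}
\|f\|_{2,q}^q\le\|f\|_{2,p}^p\,\|f\|_{2,\infty}^{q-p}\qquad\hbox{for }p<q .
\end{equation}
If countably many sets $E_j$ cover almost all of the domain of $f$, it also gives
\begin{equation}\label{subadd}
\|f\|_{2,q}^q\le\sum_j\|f\,{\bf 1}_{E_j}\|_{2,q}^q\qquad\hbox{for }q\le2 .
\end{equation}

In $\R^m$ we set $\psi_\rho=|B_\rho|^{-1}{\bf 1}_{B_\rho}$ and $K_\rho(x)=|S^{m-1}|^{-1}(|x|^{-m}-\rho^{-m})_+\,x$. Note that $\|K_\rho\|_{L^1}\le\rho$.

\begin{lemma}\label{mean}
Let $v\in W^{1,1}_{loc}(U,\R^n)$ and let $\Delta v$ be a measure. For almost every $x$ with $\overline{B_\rho(x)}\subset U$,
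$$\nabla v(x)=\psi_\rho*\nabla v(x)+K_\rho*\Delta v(x).$$
Consequently, if $\nabla v_k$ converges weakly in $L^2_{loc}$ and $\|\Delta v_k\|$ is bounded, then $\nabla v_k$ converges strongly in $L^1_{loc}$.
\end{lemma}

\noindent{\it Proof of lemma \ref{mean}:}

We have $K_\rho=\nabla\kappa$, where $\kappa$ is radial, is supported in $\overline{B_\rho}$, and satisfies $\Delta\kappa=\delta_0-\psi_\rho$. Hence $v-\psi_\rho*v=\kappa*\Delta v$, and we differentiate. For the second assertion, $\psi_\rho*\nabla v_k$ converges in $L^1_{loc}$ for fixed $\rho$, and the other term has $L^1$ norm at most $\rho\|\Delta v_k\|$.\hfill$\square$

\medskip

{\bf Notation:} $A(z,r)$ is the annulus $B_{2r}(z)\setminus B_r(z)$. The constants $C$ and $c>0$ may change from line to line.

\section{Angular Calder\'on--Zygmund type lemmas}

Let $\nu\ne0$ be a finite positive measure on $\R^2$. For $z\in\R^2$ we define
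$$I(x)=\int\frac{d\nu(y)}{|x-y|},\qquad T_z(x)=\int\min\Big(1,\frac{|y-z|}{|x-z|}\Big)\frac{d\nu(y)}{|x-y|},$$
$$P_z(r)=\int\frac{r}{r+|y-z|}\,d\nu(y),\qquad Q_z(r)=rP_z'(r)=\int\frac{r|y-z|}{(r+|y-z|)^2}\,d\nu(y).$$
We have $T_z\le I<\infty$ almost everywhere, and $Q_z\le P_z\le\|\nu\|$.

\begin{lemma}\label{annulus}
\begin{enumerate}
\item If $v$ is as in theorem \ref{CZ} and $|\Delta v|\le\nu$, then $2\pi|\nabla v-\nabla\bar v^z|\le T_z$ almost everywhere.
\item For all $r>0$ we have $\|T_z\,{\bf 1}_{A(z,r)}\|_{2,\infty}\le C\,Q_z(r)$.
\item For $s>0$ and $1<q\le2$,
$$\sum_{h\in\Z}Q_z(2^hs)\,P_z(2^hs)^{q-2}\le\frac C{q-1}\,\|\nu\|^{q-1}.$$
\end{enumerate}
\end{lemma}

\noindent{\it Proof of lemma \ref{annulus}:}

With $\mu=\Delta v$ we have
$$2\pi v(x)=\int\log|x-y|\,d\mu(y),\qquad 2\pi\bar v^z(x)=\int\log\max(|x-z|,|y-z|)\,d\mu(y).$$
The first assertion follows by differentiation, because
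$$\Big|\frac{x-y}{|x-y|^2}-\frac{x-z}{|x-z|^2}\Big|=\frac{|y-z|}{|x-y|\,|x-z|}.$$

For the second, put $\ell=|y-z|$. On $A(z,r)$ the kernel of $T_z$ is at most $\ell/(r|x-y|)$. If $\ell>4r$ it is also at most $2/\ell$. So its $L^{2,\infty}$ norm on $A(z,r)$ is at most $C\min(\ell/r,r/\ell)\le Cr\ell/(r+\ell)^2$. Since $L^{2,\infty}$ is normable, we may integrate this bound against $\nu$.

Finally, $P_z$ and $Q_z$ vary by a bounded factor on each interval $[r,2r]$. The sum is therefore at most $C\int_0^\infty P_z^{q-2}P_z'\,dr\le C\|\nu\|^{q-1}/(q-1)$.\hfill$\square$

\medskip

The next lemma is the main step. A fixed centre only gives an $L^{2,\infty}$ bound on each annulus. We improve it by letting the centre depend on the point.

\begin{lemma}\label{poisson}
There is a system of centres such that $T=\sum_j{\bf 1}_{V_j}T_{b_j}$ satisfies $\|T\|_{2,q}\le C_q\|\nu\|$ for every $q>1$.
\end{lemma}

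\noindent{\it Proof of lemma \ref{poisson}:}

\medskip

{\bf Step 1: Random centres.}

Let $\Pi=(b_j,t_j)_j$ be a Poisson process on $\R^2\times(0,\infty)$ with intensity $\nu\otimes dt$, and let $d_\Pi(x)=\inf_jt_j|x-b_j|$. Fix $x$ with $I(x)<\infty$. The set $\{(y,t):t|x-y|<s\}$ has measure $sI(x)$. So the numbers $t_j|x-b_j|$ form a Poisson process on $(0,\infty)$ of constant rate $I(x)>0$. Almost surely their infimum is attained exactly once, and
\begin{equation}\label{void}
\mathbb P\big(d_\Pi(x)\ge s\big)=e^{-sI(x)} .
\end{equation}
By Fubini's theorem, $\Pi$ is almost surely a system of centres.

Let $\Pi_j$ be $\Pi$ with its $j$-th point removed. Mecke's formula \cite[Chapter 4]{LP} states that, for every measurable $F\ge0$,
$$\mathbb E\sum_jF(b_j,t_j,\Pi_j)=\int\!\!\int_0^\infty\mathbb E\,F(z,t,\Pi)\,dt\,d\nu(z).$$

{\bf Step 2: The expected norm.}

Let $1<q\le2$ and $S(z,r,\tau)=\{x\in A(z,r):T_z(x)>\tau\}$. We apply (\ref{subadd}) to the sets $V_j\cap A(b_j,r)$ with $r\in2^\Z$. Since $t_j|x-b_j|\le d_{\Pi_j}(x)$ on $V_j$,
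$$\|T\|_{2,q}^q\le\sum_j\sum_{r\in2^\Z}\int_0^\infty\tau^{q}\,\big|\{x\in S(b_j,r,\tau):t_j|x-b_j|\le d_{\Pi_j}(x)\}\big|^{q/2}\,\frac{d\tau}\tau .$$
Mecke's formula, Jensen's inequality for the concave power $q/2$, and (\ref{void}) give
\begin{equation}\label{expect}
\mathbb E\|T\|_{2,q}^q\le\int\sum_{r\in2^\Z}\int_0^\infty\tau^q\int_0^\infty\Big(\int_{S(z,r,\tau)}e^{-t|x-z|I(x)}dx\Big)^{q/2}dt\,\frac{d\tau}\tau\,d\nu(z).
\end{equation}

Write $P=P_z(r)$ and $Q=Q_z(r)$. On $S(z,r,\tau)$ we have $|x-z|I(x)\ge r\tau$, because $I\ge T_z$. We also have $|x-z|I(x)\ge P_z(|x-z|)\ge P$, by the triangle inequality. So the integral in $t$ is at most $2|S(z,r,\tau)|^{q/2}/\max(r\tau,P)$. By lemma \ref{annulus},
$$\tau^2|S(z,r,\tau)|\le C\min(r\tau,Q)^2 .$$
We put $s=r\tau$ and use $Q\le P$. The integral in $\tau$ in (\ref{expect}) is then at most
$$C\int_0^\infty\frac{\min(s,Q)^q}{\max(s,P)}\,\frac{ds}s\le C\,Q\int_0^\infty\frac{\min(s,P)^{q-1}}{\max(s,P)}\,\frac{ds}s=\frac{Cq}{q-1}\,Q\,P^{q-2}.$$
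The third assertion of lemma \ref{annulus} now yields
$$\mathbb E\|T\|_{2,q}^q\le\frac C{(q-1)^2}\,\|\nu\|^q .$$

{\bf Step 3: One choice for all exponents.}

Let $q_h=1+1/h$. The random variable $\sum_{h\ge1}2^{-h}\big(\|T\|_{2,q_h}/\|\nu\|\big)^{q_h}$ has expectation at most a universal constant. We choose a realization which is a system of centres and for which this variable does not exceed that constant. This proves the lemma for the exponents $q_h$. The other exponents follow from the inclusions between Lorentz spaces.\hfill$\square$

\medskip

\noindent{\it Proof of theorem \ref{CZ}:}

We may assume $v\neq0$. The first inequality holds because $\p_X\bar v^{b_j}=0$ on $V_j$. The second follows from lemmas \ref{annulus} and \ref{poisson} with $\nu=|\Delta v|$. The case $q=1$ is treated in section \ref{ex2}.\hfill$\square$

\section{Angular Energy Quantization for maps with integrable Laplacian}

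A {\bf frame} is a sequence $(a_k,\lambda_k)$ such that $a_k$ converges in $B_1$ and $0<\lambda_k\to0$. Two frames are {\bf orthogonal} if
$$\frac{\lambda_k}{\lambda_k'}+\frac{\lambda_k'}{\lambda_k}+\frac{|a_k-a_k'|}{\lambda_k}\to\infty .$$
If they are not orthogonal, then along a subsequence they differ by a convergent sequence of dilations and translations, and we call them {\bf equivalent} along it. For orthogonal frames and $f,g\in L^2(\R^2)$, approximation by bounded functions of compact support gives
\begin{equation}\label{orth}
\int\frac1{\lambda_k\lambda'_k}\,\Big|f\Big(\frac{x-a_k}{\lambda_k}\Big)\Big|\,\Big|g\Big(\frac{x-a_k'}{\lambda_k'}\Big)\Big|\,dx\to0 .
\end{equation}
This also holds if one of the two frames is replaced by the constant sequence $(0,1)$.

We extend gradients by zero outside $B_1$. A map $\omega$, defined up to a constant, is the {\bf profile} of a sequence $v_k$ in a frame if $\lambda_k\nabla v_k(a_k+\lambda_k\,\cdot)\rightharpoonup\nabla\omega$ in $L^2(\R^2)$. When $\|\Delta v_k\|$ is bounded, this convergence is strong in $L^1_{loc}$ by lemma \ref{mean}.

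\medskip

\noindent{\it Proof of theorem \ref{main}:}

\medskip

{\bf Step 1: Extraction of the bubbles.}

We may assume that $\nabla u_k\rightharpoonup\nabla u_\infty$. Suppose that, along a subsequence, $u_k$ has profiles $\omega^1,\dots,\omega^l$ in pairwise orthogonal frames $(a^i_k,\lambda^i_k)$. We claim that
\begin{equation}\label{bessel}
\sum_{i\le l}\Big(\int|\nabla\omega^i|^2+\|\Delta\omega^i\|\Big)\le M .
\end{equation}
Each $\Delta\omega^i$ is a finite measure. It has no atoms, since $\nabla\omega^i\in L^2$ and points have zero capacity. Pass to a subsequence along which all the points $(a_k^j-a_k^i)/\lambda_k^i$, $j\ne i$, converge in $\R^2\cup\{\infty\}$. Let $O_i$ be a bounded open set whose closure avoids these limits. Then the sets $a_k^i+\lambda_k^iO_i$ are disjoint for large $k$. Indeed, if $\lambda^j_k\le\lambda_k^i$, then in the $i$-th frame the $j$-th set either escapes to infinity or shrinks to one of the excluded points. Lower semicontinuity gives (\ref{bessel}) with the $i$-th term restricted to $O_i$. Letting $O_i$ exhaust the complement of a finite set proves the claim.

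We now argue by induction, starting from $l=0$. Let $\gamma_l$ be the supremum of $\|\nabla\omega\|_{L^2}$ over all profiles $\omega$ of $u_k$, along further subsequences, in frames orthogonal to the first $l$ frames. If $\gamma_l=0$ we stop and set $L=l$; for later indices we put $\omega^i_k=0$ and $\gamma_i=0$. Otherwise we choose a subsequence and such a frame, with a profile $\omega^{l+1}$ satisfying $\|\nabla\omega^{l+1}\|_{L^2}\ge\gamma_l/2$. By (\ref{bessel}) we have $\gamma_l\to0$. We pass to the diagonal subsequence and set
$$w_k^l=u_k-u_\infty-\sum_{i\le l}\omega_k^i .$$
Then $\|\Delta w_k^l\|\le3M$ and $\nabla w^l_k\rightharpoonup0$. By lemma \ref{mean}, $\nabla w_k^l\to0$ in $L^1_{loc}(B_1)$.

Every profile $\omega$ of $w_k^l$ along a subsequence satisfies
\begin{equation}\label{small}
\|\nabla\omega\|_{L^2}\le\gamma_l .
\end{equation}
Indeed, if its frame is orthogonal to the first $l$ frames, then $\omega$ is a profile of $u_k$ by (\ref{orth}). Otherwise its frame is equivalent to the $i$-th one along a subsequence, for some $i\le l$. The profiles of $u_k$ and of $\omega_k^i$ then cancel, and the others are constant by (\ref{orth}), so $\nabla\omega=0$.

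\medskip

{\bf Step 2: Smallness in $L^{2,\infty}$.}

Fix $l$ and $R<1$, and let
$$\eta_k=\sup\Big\{\frac1\rho\int_{B_\rho(x)}|\nabla w_k^l|\ :\ |x|\le R,\ 0<\rho\le\frac{1-R}2\Big\}.$$
We have $\limsup\eta_k\le\sqrt\pi\,\gamma_l$. To see this, take balls which nearly attain the supremum. If their radii tend to zero, they define a frame along a subsequence, and we use (\ref{small}) and the strong $L^1_{loc}$ convergence to the profile. If their radii stay bounded below, the integrals tend to zero.

We now split the gradient as in Hedberg's inequality \cite{He}. We may assume $\eta_k>0$. Given $\tau>0$, let $\rho=\eta_k/\tau$. If $\rho\le(1-R)/2$, then $|\psi_\rho*\nabla w_k^l|\le\tau/\pi$ on $B_R$, and lemma \ref{mean} gives
$$\tau^2|\{x\in B_R:|\nabla w_k^l|>\tau\}|\le2\tau\,\|K_\rho*\Delta w_k^l\|_{L^1}\le6M\eta_k .$$
If $\rho>(1-R)/2$, Chebyshev's inequality bounds the same quantity by $2\eta_k(1-R)^{-1}\|\nabla w_k^l\|_{L^1(B_R)}$, which tends to zero. Hence, with $C$ independent of $R$ and $l$,
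\begin{equation}\label{weak}
\limsup_{k\to\infty}\|\nabla w_k^l\|_{L^{2,\infty}(B_R)}^2\le CM\gamma_l .
\end{equation}

{\bf Step 3: Conclusion in the general case.}

Take $\chi_l\in C_c^\infty(B_1,[0,1])$ equal to $1$ on $B_{1-1/l}$. Let $c_k^l$ be the mean of $w_k^l$ on $B_{1/2}$, and set $v_k^l=\chi_l(w_k^l-c_k^l)$. By the Sobolev--Poincar\'e inequality, $w_k^l-c_k^l\to0$ in $L^2_{loc}$. So the terms containing derivatives of $\chi_l$ vanish in the limit, and
$$\limsup_{k\to\infty}\|\Delta v_k^l\|\le3M,\qquad\limsup_{k\to\infty}\|\nabla v_k^l\|_{2,\infty}^2\le CM\gamma_l .$$
If $l'_k\to\infty$ slowly enough, the maps $v_k=v_k^{l'_k}$ therefore satisfy
\begin{equation}\label{vk}
\|\Delta v_k\|\le3M+1\ \hbox{ for large }k,\qquad\|\nabla v_k\|_{2,\infty}\to0 .
\end{equation}
Let $l_k=\min(l'_k,L)$. On each compact subset of $B_1$ we have $\nabla v_k=\nabla w_k$ for large $k$.

We apply theorem \ref{CZ} to $v_k$. This gives a system of centres, and we set $Y_k=\sum_j{\bf 1}_{V_j}\nabla\bar v_k^{b_j}$. The fields $Z_k=\nabla v_k-Y_k$ are bounded in $L^{2,p}$ for every $p>1$. Since $|\p_{X_k}v_k|\le\min(|Z_k|,|\nabla v_k|)$, we obtain (\ref{concl}) from (\ref{vk}) and (\ref{interp}).

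For the more precise assertion it remains, by (\ref{interp}), to show that $\|Z_k\|_{2,\infty}\to0$. Let $\delta_k=\|\nabla v_k\|_{2,\infty}$. Averaging over the rotations about $b_j$ shows that $\|\nabla\bar v_k^{b_j}\|_{2,\infty}\le C\delta_k$. Hence $\|Z_k{\bf 1}_{V_j}\|_{2,\infty}\le C\delta_k$ for each $j$. Now step 2 of the proof of lemma \ref{poisson} estimates the cells one at a time, so it bounds the expectation of the larger quantity $\sum_j\|T{\bf 1}_{V_j}\|_{2,q}^q$. Using this quantity in step 3 of that proof, we choose the centres so that in addition
$$\sum_j\|Z_k{\bf 1}_{V_j}\|_{2,3/2}^{3/2}\le C\|\Delta v_k\|^{3/2}.$$
Applying (\ref{interp}) on each cell and summing, we get $\|Z_k\|_{2,2}^2\le C\delta_k^{1/2}\|\Delta v_k\|^{3/2}\to0$, which is enough.

\medskip

{\bf Step 4: The antisymmetric case.}

Assume (\ref{sys}) with $\Omega_k$ antisymmetric. We use two known facts about $W^{1,2}$ solutions of $-\Delta u=\Omega\cdot\nabla u$ with $\Omega\in L^2$ antisymmetric.
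\begin{enumerate}
\item[(a)] The system passes to the limit when $\nabla u$ and $\Omega$ converge weakly in $L^2$ \cite[Theorem I.5]{Ri}.
\item[(b)] There is $\eps_0>0$ such that $\int_{B_s(x)}|\Omega|^2\le\eps_0$ implies $\int_{B_{s/4}(x)}|\nabla u|^4\le Cs^{-2}\|\nabla u\|_{L^2(B_s(x))}^4$; see \cite{ST} and \cite[Theorem 3.2]{LR}.
\end{enumerate}
Along a subsequence, $\Omega_k\rightharpoonup\Omega_\infty$ and $\lambda_k^i\Omega_k(a_k^i+\lambda_k^i\,\cdot)\rightharpoonup\Omega^i$. By (a), $u_\infty$ and $\omega^i$ solve the corresponding systems. Letting $s\to\infty$ in (b) gives $\int|\Omega^i|^2>\eps_0$, while the proof of (\ref{bessel}) gives $\sum_i\int|\Omega^i|^2\le M$. So $L$ is finite.

Let $\Omega_k^i$ be the potential of $\omega^i_k$, obtained by rescaling $\Omega^i$, and set
$$g=\Big(|\Omega_k|^2+|\Omega_\infty|^2+\sum_i|\Omega_k^i|^2\Big){\bf 1}_{B_1},\qquad s(x)=\sup\Big\{s\le1:\int_{B_s(x)}g\le\eps_0\Big\}.$$
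The function $s$ is positive and $1$-Lipschitz. Among the balls $B_{s(x)}(x)$ with $x\in\overline{B_1}$, we repeatedly select one of least radius which is disjoint from those already selected. At most two selected balls have radius $1$, and each of the others carries $g$-mass $\eps_0$. So the selection stops after at most $3M/\eps_0+2$ steps. If $B_{s(b)}(b)$ is the first selected ball which meets $B_{s(x)}(x)$, then $s(b)\le s(x)$, and so $s(b)+|x-b|\le3s(x)$.

We add the pairs $(b,\min(s(b),1/k))$ to the list of the $(a_k^i,\lambda_k^i)$, with constant bubbles. Along a subsequence their number is fixed and the points converge in $\overline{B_1}$. The function $d_k$ of (\ref{LRfield}) satisfies $d_k\le3s$. Fix $R<1$ and let $c_R=(1-R)/12$. Applying (b) to each term of $w_k$, we get
\begin{equation}\label{L4}
\int_{B_{c_Rd_k(x)}(x)}|\nabla w_k|^4\le C\,d_k(x)^{-2}\qquad\hbox{for }x\in B_R ,
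\end{equation}
with $C$ independent of $k$.

Let $V$ be the part of $B_R$ where the minimum in (\ref{LRfield}) is attained by a given pair $(a,\lambda)$. For $r=2^h\lambda$ with $h\ge0$, we have $r\le d_k\le3r$ on $V\cap A(a,r)$. This set is covered by a bounded number of the balls in (\ref{L4}), so the integral of $|\nabla w_k|^4$ over it is at most $Cr^{-2}$. We combine this with lemma \ref{annulus} for $\nu=|\Delta v_k|$. For large $k$ and all $\tau>0$,
$$\tau^2|\{x\in V\cap A(a,r):|\p_{X_k}w_k|>\tau\}|\le C\min\Big(r\tau,\ Q_a(r),\ \frac1{r\tau}\Big)^2 .$$
For $1<p\le2$ it follows that
$$\|{\bf 1}_{V\cap A(a,r)}\,\p_{X_k}w_k\|_{2,p}^p\le C\,Q_a(r)\int_0^\infty\min(t,1/t)^{p-1}\frac{dt}t\le C_p\,Q_a(r).$$
On $V\cap B_\lambda(a)$ the same argument without $Q_a$ gives the bound $C_p$. By the third assertion of lemma \ref{annulus} with $q=2$, the sum of the $Q_a(2^h\lambda)$ is bounded. So (\ref{subadd}) shows that $\p_{X_k}w_k$ is bounded in $L^{2,p}(B_R)$. We conclude by (\ref{vk}) and (\ref{interp}).\hfill$\square$

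\section{Area and Energy Quantization}

\noindent{\it Proof of theorem \ref{area}:}

We use a splitting of Brezis--Lieb type \cite{BL}. For fixed $l$, the product of any two distinct functions among
$$|\nabla u_\infty|,\ |\nabla\omega_k^1|,\ \dots,\ |\nabla\omega_k^l|,\ |\nabla w_k^l|$$
tends to zero in $L^1(B_1)$. For the products which do not contain $w_k^l$, this is (\ref{orth}). For the others, note that $|\nabla w_k^l|$ and its rescalings in the first $l$ frames are bounded in $L^2$ and tend to zero in $L^1_{loc}$. They therefore tend to zero weakly in $L^2$. In step 3 of the previous proof we let $l_k'$ grow so slowly that the sum of all these products, with $l=l_k$, tends to zero in $L^1$.

A locally Lipschitz, positively $2$-homogeneous function satisfies $|\Phi(A+B)-\Phi(A)-\Phi(B)|\le C|A||B|$. Hence, for every such function,
\begin{equation}\label{split}
\Phi(\nabla u_k)-\Phi(\nabla u_\infty)-\sum_{i\le l_k}\Phi(\nabla\omega_k^i)-\Phi(\nabla w_k)\to0\quad\hbox{in }L^1(B_1).
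\end{equation}
The choice $\Phi(A)=|A|^2$ shows that $\nabla w_k$ is bounded in $L^2$. If $\Phi$ vanishes on the matrices of rank one, then $|\Phi(\nabla w_k)|\le C|\nabla w_k|\,|\p_{X_k}w_k|$, which tends to zero in $L^1_{loc}$ by (\ref{concl}). By (\ref{bessel}) and dominated convergence, the sum in (\ref{split}) converges to the stated sum of Dirac masses. This proves the first assertion.

Suppose that $H(u_k)$ is locally equi-integrable. Since $\nabla u_k\to\nabla u_\infty$ in measure, $H(u_k)\to H(u_\infty)$ in $L^1_{loc}$. Then (\ref{split}) with $\Phi=|H|$ gives
$$\sum_{i\le l_k}|H(\omega_k^i)|+|H(w_k)|\to0\quad\hbox{in }L^1_{loc}.$$
Thus $H(\omega^i)=0$ for all $i$. Finally, $|\nabla w_k|^2=|H(w_k)|+2\sigma(\nabla w_k)^2$ and $\sigma(\nabla w_k)\le|\p_{X_k}w_k|$, so $\nabla w_k\to0$ in $L^2_{loc}$.\hfill$\square$

\section{Angular Energy in neck regions in arbitrary dimension}

This section uses only lemma \ref{mean}. The idea is that $\nabla u$ is far from rank one only where nearby values of $\Delta u$ point in different directions of $\R^n$. Averaging such values decreases the $L^1$ norm, and the total decrease over all scales is at most $\|\Delta u\|$. For $a,b\in\R^n$ we set
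$$D(a,b)=|a||b|-a\cdot b\ \ge0 .$$

\begin{lemma}\label{alg}
On any measure space, let $f$ be integrable with values in $\R^n$, and let $g$ be measurable with values in the closed unit ball of $\R^m$. Then
$$\sigma\Big(\int f\otimes g\Big)^2\le2\iint D(f(y),f(z))\,dy\,dz .$$
\end{lemma}

\noindent{\it Proof of lemma \ref{alg}:}

Let $S=\int|f|$, and write $\int f=Ve$ with $V\ge0$ and $|e|=1$. The part $f'$ of $f$ orthogonal to $e$ satisfies $|f'|^2\le2|f|(|f|-f\cdot e)$. The matrix $\int(f-f')\otimes g$ has rank at most one. By the Cauchy--Schwarz inequality, the left-hand side is therefore at most
$$\Big(\int|f'|\Big)^2\le2S(S-V)\le2(S^2-V^2),$$
and $S^2-V^2=\iint D(f(y),f(z))$.\hfill$\square$

\medskip

\noindent{\it Proof of theorem \ref{high}:}

\medskip

{\bf Step 1: Successive averages.}

For $j\in\Z$ let $r_j=8^{-j}$, and let $\phi_j=\psi_{r_j}*\psi_{r_{j+1}}*\cdots$ be the infinite convolution. Then $\phi_j=r_j^{-m}\phi_0(\cdot/r_j)$, and $\phi_0$ is a probability density supported in $\overline{B_{8/7}}$. It is smooth, because the Fourier transform of each factor decays like a negative power.

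For $h<j$ let $p_{h,j}=\psi_{r_h}*\cdots*\psi_{r_{j-1}}$. This probability density is supported in $B_{2r_h}$. The convolution of its factors after the first is supported in $B_{r_h/7}$, so
\begin{equation}\label{flat}
p_{h,j}=|B_{r_h}|^{-1}\quad\hbox{on }B_{6r_{h+1}} .
\end{equation}

We extend $\mu=\Delta u$ by zero outside $U$, and set $F_j=\phi_j*\mu$ and $n_j=\|F_j\|_{L^1(\R^m)}$. Since $F_h=p_{h,j}*F_j$, the sequence $n_j$ is non-decreasing. It is bounded by $\|\mu\|$.

The sets $E_i=\{x\in U:\rho_\eps(x)>20r_i\}$ increase with $i$, and their union contains every Lebesgue point of $u$. Let $x\in E_i$. We subtract from $u$ its mean on $B_{20r_i}(x)$ and put the derivatives on the mollifier. This gives
\begin{equation}\label{bounds}
|\phi_i*\nabla u(x)|\le\frac{C\eps}{r_i},\qquad|F_{i+2}|\le\frac{C\eps}{r_i^2}\quad\hbox{on }B_{17r_i}(x).
\end{equation}

{\bf Step 2: A pointwise bound.}

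Let $x\in E_h$ be a Lebesgue point of $\nabla u$. For $j\ge h$, lemma \ref{mean} applied to the smooth map $\phi_{j+1}*u$ gives
$$(\phi_{j+1}-\phi_j)*\nabla u(x)=K_{r_j}*F_{j+1}(x)=(K_{r_j}*\psi_{r_{j+1}})*F_{j+2}(x).$$
The kernel $K_{r_j}*\psi_{r_{j+1}}$ is supported in $B_{2r_j}$ and bounded by $Cr_j^{1-m}$. For $i\le j$ we define
$$W_{ij}(x)=r_ir_j\avint_{B_{2r_i}(x)}\avint_{B_{2r_j}(x)}D\big(F_{i+2}(y),F_{j+2}(z)\big)\,dz\,dy,\qquad W=\sum_{i\le j}{\bf 1}_{E_i}W_{ij}.$$
We apply lemma \ref{alg} on the disjoint union of the balls $B_{2r_j}(x)$, $h\le j\le J$, where the $j$-th ball carries the measure $Cr_j^{1-m}dy$ and the function $F_{j+2}$. Letting $J\to\infty$, we find
$$\sigma\big(\nabla u(x)-\phi_h*\nabla u(x)\big)^2\le C\sum_{h\le i\le j}W_{ij}(x)\le C\,W(x).$$
If $\rho_\eps(x)<\infty$, we take the least $h$ with $x\in E_h$, so that $r_h\ge\rho_\eps(x)/160$. If $\rho_\eps(x)=\infty$, we let $h\to-\infty$. Since $\sigma$ is $1$-Lipschitz, (\ref{bounds}) gives
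\begin{equation}\label{point}
\Big(\sigma(\nabla u)-\frac{C\eps}{\rho_\eps}\Big)_+^2\le C\,W\quad\hbox{almost everywhere in }U.
\end{equation}

{\bf Step 3: Summation over the scales.}

For $i\le j$ let $G_{ij}=p_{i-1,j+2}*|F_{j+2}|$. By the triangle inequality,
\begin{equation}\label{chain}
|F_{i-1}|\le G_{ii}\le G_{ij},\qquad\int_{\R^m}\big(G_{ij}-|F_{i-1}|\big)=n_{j+2}-n_{i-1}.
\end{equation}
Let $\xi\in\R^m$. We use in turn Fubini's theorem, (\ref{flat}) together with $D\ge0$, the definition of $D$, and (\ref{chain}):
\begin{align*}
\avint_{B_{r_i}(\xi)}W_{ij}
&\le Cr_ir_j\avint_{B_{3r_i}(\xi)}\avint_{B_{3r_i}(\xi)}D\big(F_{i+2}(y),F_{j+2}(z)\big)\,dz\,dy\\
&\le Cr_ir_j\iint p_{i-1,i+2}(\xi-y)\,p_{i-1,j+2}(\xi-z)\,D\big(F_{i+2}(y),F_{j+2}(z)\big)\,dz\,dy\\
&=Cr_ir_j\big(G_{ii}G_{ij}-|F_{i-1}|^2\big)(\xi)\\
&\le2Cr_ir_j\,G_{ii}(\xi)\,\big(G_{ij}-|F_{i-1}|\big)(\xi).
\end{align*}
The number $G_{ii}(\xi)$ is an average of $|F_{i+2}|$ over $B_{16r_i}(\xi)$. If $B_{r_i}(\xi)$ meets $E_i$, it is at most $C\eps r_i^{-2}$ by (\ref{bounds}). Integrating over these $\xi$, we obtain
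$$\int_{E_i}W_{ij}\le C\,\eps\,8^{i-j}\,(n_{j+2}-n_{i-1}).$$
For fixed $h=j-i$ the sum over $i$ telescopes, and therefore
$$\int_UW\le C\eps\sum_{h\ge0}8^{-h}\sum_{i\in\Z}(n_{i+h+2}-n_{i-1})\le C\eps\,\|\mu\|\sum_{h\ge0}8^{-h}(h+3).$$
Together with (\ref{point}), this proves (\ref{highloc}).

If $U=\R^m$ and $\eps>\|u\|_{BMO}$, then $\rho_\eps\equiv\infty$, and we get (\ref{highglob}). On $N_\eps(u)$ we have $\eps/\rho_\eps\le\eps|\nabla u|$. Hence
$$\int_{N_\eps(u)}\sigma(\nabla u)^2\le C\eps\|\Delta u\|+C\eps^2\int_U|\nabla u|^2,$$
which gives (\ref{highneck}).\hfill$\square$

\appendix
\section{Optimality of the results}

We fix a smooth non-decreasing function $\zeta$ with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$.

\subsection{No quantization in $L^{2,1}$, even for antisymmetric potentials}

On $B_1$ we use the conformal coordinates $t=k+\log|x|<k$ and $\theta$. Let $\chi\in C_c^\infty((\frac14,1),[0,1])$ be equal to $1$ on $[\frac12,\frac34]$. For large $k$ we define $u_k=(f(t),g(t)e^{i\theta})\in\R\times\C$ by
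$$g=\sech t+\frac{\chi(t/k)}k,\qquad f'=\Big(\frac{\zeta(t)}k+g^2-g'^2\Big)^{1/2},\qquad f(-\infty)=-1 .$$
For $t\le k/4$ we have $g^2-g'^2=\sech^4t$. For $t\ge k/4$ the functions $g,g',g''$ are $O(1/k)$. So $f$ is well defined and smooth. For $t\le0$ we have $u_k(x)=\omega(e^kx)$, where $\omega$ is the inverse stereographic projection. Moreover $|\p_\theta u_k|=g$ and $|\p_tu_k|^2=g^2+\zeta/k$, so the energies are bounded.

The vector $\Lambda=(\p_t^2+\p_\theta^2)u_k=(f'',(g''-g)e^{i\theta})$ satisfies $\Lambda\cdot\p_\theta u_k=0$ and $\Lambda\cdot\p_tu_k=\zeta'/(2k)$. With $a\wedge b=ab^T-ba^T$, the map $u_k$ therefore solves $-\Delta u_k=\Omega_k\cdot\nabla u_k$ for the antisymmetric potential
$$\Omega_k=-\frac{\Lambda\wedge\p_\theta u_k}{|\p_\theta u_k|^2}\,d\theta\quad\hbox{if }0\le t\le1,\qquad\Omega_k=-\frac{\Lambda\wedge\p_tu_k}{|\p_tu_k|^2}\,dt\quad\hbox{otherwise.}$$
For $t\le k/4$ we have $|\Lambda|\le C\sech^2t$, so $|\Omega_k|\le C\sech t$ in the metric $dt^2+d\theta^2$. For $t\ge k/4$ we have $|\Lambda|\le C/k$ and $|\p_tu_k|\ge k^{-1/2}$, so $|\Omega_k|\le Ck^{-1/2}$. Thus (\ref{sys}) holds.

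The map $w_k=u_k-\omega(e^k\,\cdot)=(f-\tanh t,\ k^{-1}\chi(t/k)e^{i\theta})$ satisfies $|\nabla w_k|\le Ck^{-1/2}/|x|$. Hence $u_\infty$ is constant, $\omega$ is the only bubble, and $w_k$ is the remainder. For $k/2\le t\le3k/4$ the vectors $\p_tw_k$ and $\p_\theta w_k$ are orthogonal, with lengths $(1+o(1))k^{-1/2}$ and $1/k$. So every unit field $X$ satisfies
$$|\p_Xw_k|\ge\frac1{k|x|}\qquad\hbox{for }e^{-k/2}\le|x|\le e^{-k/4}.$$
It follows that $\|\p_Xw_k\|_{L^{2,1}(B_{1/2})}\ge c>0$. The radial energy of $w_k$ does not tend to zero either; that phenomenon already appears in the published version of \cite{LR}.

\subsection{No estimate in $L^{2,1}$}\label{ex2}

We take the target $\R^2=\C$, an integer $h\ge1$ and $\beta=h^{-1/2}$. Let $v$ be the logarithmic potential of a finite sum of atoms in $B_{1/2}$. We replace one atom $\alpha\delta_a$ by
$$\frac\alpha2(1+i\beta)\,\delta_{a+s}+\frac\alpha2(1-i\beta)\,\delta_{a-s},$$
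and call $v_s$ the new potential. As $s\to0^+$ we have $\nabla v_s\to\nabla v$ almost everywhere. Moreover $\nabla(v_s(a+s\,\cdot))$ converges, locally uniformly away from $\pm1$, to the gradient of
$$\frac\alpha{4\pi}\Big(\log|x^2-1|+i\beta\log\Big|\frac{x-1}{x+1}\Big|\Big).$$
On a fixed disc away from the real axis, this gradient has $\sigma\ge c|\alpha|\beta$. So $\sigma(\nabla v_s)\ge c|\alpha|\beta/s$ on a set of measure $cs^2$. We use this for the large levels in the definition of the Lorentz norm, and Fatou's lemma for the bounded levels. This gives
$$\liminf_{s\to0}\|\sigma(\nabla v_s)\|_{L^{2,1}(B_1)}\ge\|\sigma(\nabla v)\|_{L^{2,1}(B_1)}+c|\alpha|\beta .$$

Start from $\delta_0$ and split every atom, one at a time and with $s$ small enough, for $h$ generations. The total variation stays between $1$ and $(1+\beta^2)^{h/2}\le\sqrt e$. Each generation adds at least $c\beta$ to the norm. After multiplication by a fixed cut-off function, we obtain a map $v$ with $\|\Delta v\|\le C$ and $\|\p_Xv\|_{2,1}\ge c\sqrt h$ for every unit field $X$.

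\subsection{The number of centres and the bound on the Laplacian}

The next example is modelled on the lattices of vortices in \cite{GT}. Take disjoint discs $B_{1/k}(z_\alpha)\subset B_{1/2}$, in number comparable to $k^2$. Define $f$ by $f(0)=0$ and
$$f'(t)=k^{-3}\,\zeta(-t)\,(1+|t|k^{-4})^{-2}.$$
Set $y_k(x)=\sum_\alpha f(\log(k|x-z_\alpha|))$ and $u_k=(x_1,y_k)$. Each disc carries an energy of $y_k$ comparable to $k^{-2}$. Also $\Delta y_k\in L^1$ and $\|\Delta y_k\|\le C/k$. So every profile is harmonic with finite energy, hence constant, and the remainder is $w_k=(0,y_k)$.

Where $t=\log(k|x-z_\alpha|)\le-1$, we have
$$|\Delta y_k|=\frac{2\,|\nabla y_k|}{(k^4+|t|)\,|x-z_\alpha|}.$$
Elsewhere $|\Delta y_k|\le C/k\le Ck^{-1}|\nabla u_k|$. Thus $-\Delta u_k=\Omega_k\cdot\nabla u_k$ for a potential, not antisymmetric, with $\int|\Omega_k|^2\le Ck^{-2}$.

Suppose that at each point $X_k$ is the angular direction about one of $l$ points, where $l$ is fixed. All but $l$ of the discs contain none of these points. In such a disc, a fraction $1-o(1)$ of the energy of $y_k$ lies in $\{t\le-k\}$. There the $l$ angular directions are within $o(1)$ of constant unit vectors $e_1,\dots,e_l$. Since $\min_i|e_i\cdot e|\ge c/l$ for half of the unit vectors $e$, we get
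$$\liminf_{k\to\infty}\int_{B_{1/2}}|\p_{X_k}w_k|^2\ge c/l^2 .$$

Finally, let $N_k\to\infty$ at any rate, and let $u_k=N_k^{-1}(\sin N_kx_1,\sin N_kx_2)$. Then $\|\Delta u_k\|\le CN_k$. The gradients are bounded and tend weakly to zero, so there are no bubbles. Yet $\int_{B_{1/2}}\sigma(\nabla u_k)^2$ has a positive limit.

\end{document}
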